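\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\geh}{\mathfrak g}
\newcommand{\RC}{\operatorname{RC}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}

\begin{document}

\title{Affine crystal structure on rigged configurations of arbitrary affine type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit rule for the Kashiwara operators $e_0$ and $f_0$ on rigged configurations. We prove that the resulting affine crystal is isomorphic to the corresponding tensor product of Kirillov--Reshetikhin crystals, for every affine type and any number of factors. Along the way we show that every Kirillov--Reshetikhin module has a crystal pseudobase. As an application we obtain the level-restricted fermionic formula in type $D_n^{(1)}$.
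\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rigged configurations go back to the work of Kerov, Kirillov and Reshetikhin on the Bethe Ansatz~\cite{KKR}. They are expected to model every tensor product of Kirillov--Reshetikhin (KR) crystals. For the classical Kashiwara operators this is known in all nonexceptional types. A bijection was constructed in type $A$ in~\cite{KSS}, in type $D$ in~\cite{OSSS}, and in the other nonexceptional types in~\cite{OSS18}. It intertwines the classical operators of~\cite{S06,SS15}; see~\cite{DS,Sak}. In exceptional types there is a bijection for products of single columns and for products of minuscule factors~\cite{Scr}.

Much less is known about $e_0$ and $f_0$. In type $A$ they are obtained from promotion~\cite{SW}. Okado, Sakamoto and Schilling~\cite{OSS13} described them for a single crystal $B^{r,s}$ of type $D_n^{(1)}$ by means of $\pm$-diagrams, and further single crystals were treated in~\cite{SS15}. For general tensor products outside type $A$, we know of no description other than transport through the bijection. In exceptional types some of the crystals themselves were missing. Their existence, conjectured in~\cite{HKOTY,HKOTT}, was established in many cases in~\cite{OS,Nao,BS,NS21}. This left open the nodes $3,5$ of $E_7^{(1)}$, the nodes $3,\dots,7$ of $E_8^{(1)}$, and the node $3$ of $F_4^{(1)}$ and $E_6^{(2)}$, in the labeling of~\cite{NS21}. See~\cite{JS} for a recent account and for a uniform model at the special nodes.

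Our main result (Theorems~\ref{thm.main} and~\ref{thm.fold}) extends the affine crystal isomorphism of~\cite{OSS13} to all tensor products in all affine types. The rule uses no diagram automorphism. In simply-laced types one considers the collections of strings whose simple roots add up to the highest root, and gives each of them a score. The largest score is $\varphi_0$. The operator $f_0$ removes a box from each string of the shortest optimal collection, and $e_0$ adds a box to each string of the longest one. The other types follow by folding. To make the statement unconditional we first prove that all KR modules have crystal pseudobases (Theorem~\ref{thm.exist}).

We use several earlier ideas. The positivity argument in Theorem~\ref{thm.exist} adapts Tadi\'c's proof that Speh representations are unitary~\cite{Tad}. Maximizing over subconfigurations comes from the ultradiscrete tau functions of~\cite{KSY}. Our construction of the bijection is inspired by the inverse scattering method and the separation of colors for box-ball systems~\cite{KOSTY,Tak}. The operators $\rho_a$ below are essentially the $*$-operators of~\cite{SaS}. In type $A$, level restriction was described by Schilling and Shimozono~\cite{SSh}, which amounts to a formula for $\varepsilon_0$ on highest weight elements.

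Section~\ref{sec.crystals} treats KR crystals and Section~\ref{sec.rc} rigged configurations. The affine operators are defined in Section~\ref{sec.affine}, and the isomorphism is constructed in Section~\ref{sec.bij}. Section~\ref{sec.fold} deals with folding, and Section~\ref{sec.level} with level restriction.

\section{Background on crystals}\label{sec.crystals}

\subsection{Notation}
Let $\geh$ be an affine Kac--Moody algebra with index set $I$ and simple coroots $h_i$. Put $I_0=I\setminus\{0\}$, and let $\alpha_a,\varpi_a$ $(a\in I_0)$ be the classical simple roots and fundamental weights. Tensor products of crystals follow the anti-Kashiwara convention. Thus $f_i$ acts on the right factor of $b\ot b'$ if and only if $\varphi_i(b')>\varepsilon_i(b)$, and
\begin{equation}\label{eq.tensor}
\varphi_i(b\ot b')=\max\bigl(\varphi_i(b),\ \varphi_i(b')+\langle h_i,\wt b\rangle\bigr).
\end{equation}
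A finite crystal is \textbf{simple} if the weights of its extremal elements form one Weyl group orbit and have multiplicity one. Simple crystals are connected, and tensor products of simple crystals are simple~\cite{AK}.

\subsection{Kirillov--Reshetikhin crystals}
Assume $\geh\ne A_{2n}^{(2)}$; for that type see~\cite{OS,OSS18}. We work over $\mathbb Q(q)$, where $q$ is the parameter $q_s$ of~\cite{NS21}. Let $A$ be the ring of functions regular at $q=0$. Let $K_\Z$ be the ring of fractions $q^kf/g$ with $k\in\Z$, $f,g\in\Z[q]$ and $g(0)=1$. For a module $M$, let $M_z$ be its twist by $e_0\mapsto ze_0$, $f_0\mapsto z^{-1}f_0$. A pairing is \textbf{admissible} if the adjoints of $q^h,e_i,f_i$ are $q^h$, $q_i^{-1}t_i^{-1}f_i$, $q_i^{-1}t_ie_i$. Tensor products of admissible pairings are admissible, and an admissible form on $M$ pairs $M_z$ admissibly with $M_{1/z}$.

The KR module $W=W^{r,s}$ is the simple module with the same highest $\ell$-weight as $\bigotimes_{j=1}^sW^{r,1}_{\xi^{s+1-2j}}$, where $\xi$ is a positive power of $q$ depending on $r$. Its weight space of highest weight $s\varpi_r$ is spanned by a vector $u$. We use three known facts.

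\begin{enumerate}
\item[(W1)] $W$ has a nondegenerate symmetric admissible form with $(u,u)=1$, which takes values in $K_\Z$ on the $K_\Z$-form generated by $u$. For $s=1$ it is positive definite for small $q>0$. See \cite{KMN,Nak04} and \cite[Section 2]{NS21}.
\item[(W2)] $W_z\ot W$ is simple unless $z$ is a root of unity times a power of $q$. For $q\in(0,1)$ it is simple whenever $\xi^2<z<\xi^{-2}$. See~\cite{Cha} for untwisted types. In all types, right-negativity (\cite[Lemma 4.4]{Her06}, \cite[Section 6]{Her10}) leaves only one dominant monomial in the product of the two $q$-characters.
\item[(W3)] For one of the two values $z=\xi^{\pm1}$, the module $W_z\ot W_{1/z}$ has simple head $W^{r,s+1}\ot W^{r,s-1}$. This is the $T$-system~\cite{Nak03,Her06,Her10} combined with the simplicity of heads~\cite{KKKO}.
\end{enumerate}
The Grothendieck ring is commutative (see~\cite{Her10}), so a simple tensor product is isomorphic to the product in the opposite order.

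\begin{theorem}\label{thm.exist}
Every $W^{r,s}$ has a crystal pseudobase, and its crystal $B^{r,s}$ is simple. There are affine crystal isomorphisms $B^{r,s}\ot B^{r',s'}\cong B^{r',s'}\ot B^{r,s}$.
\end{theorem}

\begin{proof}
\textbf{Step 1: positivity.} Specialize $q$ to a small positive transcendental number. We show by induction on $s$ that the form is positive definite. Suppose this holds for $W=W^{r,s}$.

For $\xi<z<\xi^{-1}$ the module $M(z)=W_z\ot W_{1/z}$ is simple by (W2). Hence there is a unique isomorphism $\check R_z:M(z)\to M(1/z)$ fixing $u\ot u$. It is continuous in $z$, and $\check R_1$ is the identity. The form $(x,\check R_zy)$ on $M(z)$ is admissible and nondegenerate. It is symmetric, because admissible forms on $M(z)$ are unique up to a scalar. It is positive definite at $z=1$, and therefore on the whole interval.

Let $z$ tend to the endpoint in (W3). After rescaling the forms and passing to a subsequence, we obtain a nonzero positive semidefinite admissible form on the limit module. The quotient by its radical is semisimple, so it equals $W^{r,s+1}\ot W^{r,s-1}$. By uniqueness, the product form on this module is positive definite. Hence so is the form on $W^{r,s+1}$.

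\textbf{Step 2: the lattice.} Return to an indeterminate $q$. By Step 1, $(x,x)$ has positive lowest order coefficient for all $x\ne0$. It follows as in~\cite[Section 2]{KMN} that $\cL=\{x\mid (x,x)\in A\}$ is a crystal lattice. Moreover, on the positive definite space $\overline W=\cL/q\cL$ the Kashiwara operators $\tilde e_i,\tilde f_i$ are mutually adjoint partial isometries. They preserve the $K_\Z$-form, since quantum integers are units in $K_\Z$. The image of this form in $\overline W$ has integral inner products.

Let $\mathcal B$ be the set of nonzero vectors obtained from $\pm u$ by Kashiwara operators. They are integral of norm at most one, hence of norm one. So any two of them are orthogonal or equal up to sign, and $\tilde f_ib=b'$ is equivalent to $\tilde e_ib'=b$ on $\mathcal B$. It remains to see that $\mathcal B$ spans $\overline W$ and is simple.

\textbf{Step 3: extremal vectors.} Extend the constants to $\mathbb C$ and the form to a Hermitian form. Let $S_i$ be the unitary operator on $\overline W$ that acts on weight $\mu$ as $\tilde f_i^{\,m}$ or $\tilde e_i^{-m}$, according to the sign of $m=\langle h_i,\mu\rangle$. Call a weight vector extremal if each of its images under words in the $S_i$ is killed, for every $i$, by $\tilde e_i$ or by $\tilde f_i$. We claim that a nonzero extremal vector of dominant weight $\lambda$ has $\lambda=s\varpi_r$.

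Let $\check R(z):W_z\ot W\to W\ot W_z$ be the intertwiner fixing $u\ot u$. It is rational in $z$. By (W2), $\check R(1)$ is the identity, and $d(z)\check R(z)$ is a Laurent polynomial in $z$, where $d$ is a product of factors $1-\omega q^kz^{\pm1}$ with $\omega$ a root of unity, $k\ge0$ and $(\omega,k)\neq(1,0)$. For constants $z$ on the unit circle near $1$, both modules are simple and the Hermitian form is admissible on them. So $\check R(z)$ is unitary and preserves $\cL\ot\cL$. By interpolation, the coefficients of $d(z)\check R(z)$ preserve $\cL\ot\cL$ as well. Thus the reduction $\overline R(z)$ modulo $q$ is continuous at $z=1$, where it is the identity.

Let $S$ be a word in the $S_i$ representing a translation $t_\nu$. It preserves the space of extremal vectors of weight $\lambda$; choose an eigenvector $x$ there. Since $s\varpi_r$ and $\lambda$ lie in the same closed chamber, $S(u\ot x)=Su\ot Sx$. Twisting a factor of weight $\mu$ by $z$ multiplies this by $z^{-(\nu|\mu)}$. Hence $u\ot x$ is an eigenvector of $S$ both in $W_z\ot W$ and in $W\ot W_z$, and the ratio of the eigenvalues is $z^{(\nu|\lambda-s\varpi_r)}$. These two unitary operators are intertwined by $\overline R(z)$, and $(\overline R(z)(u\ot x),u\ot x)\ne0$ for $z$ near $1$. So the ratio is $1$ for all such $z$ and all $\nu$, which proves the claim.

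\textbf{Step 4.} The orthogonal complement of $\mathcal B$ is stable under all Kashiwara operators. If it were nonzero, its vectors of a dominant weight of maximal length would be extremal. By Step 3 they would be multiples of $u$, which is absurd. So $\mathcal B$ is a crystal pseudobase, and it is simple by Step 3.

Finally, $W^{r,s}\ot W^{r',s'}$ has a positive definite form and a connected crystal, so it is a simple module. The normalized isomorphism onto the opposite product is an isometry. It therefore preserves the lattices, and by connectedness also the pseudobases.
\end{proof}

For a multiplicity array $L=(L^{(r)}_s)$, let $B_L$ be the tensor product with $L^{(r)}_s$ factors $B^{r,s}$, and let $u_L$ be its element of highest weight. Simple crystals have no nontrivial automorphisms, so the different orders of the factors are canonically identified. We write $u_{r,s}$ for the highest element of $B^{r,s}$ and $u_a=u_{a,1}$. Note that $\varphi_0(u_L)=0$.

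\section{Rigged configurations}\label{sec.rc}

Until Section~\ref{sec.fold}, $\geh$ is of type $A_n^{(1)}$, $D_n^{(1)}$ or $E_n^{(1)}$. Roots have square length $2$, and $\theta=\sum_a\theta_a\alpha_a$ is the highest root.

A \textbf{string} $t=(a,i_t,y_t)$ has a color $a\in I_0$, a length $i_t$ and a \textbf{corigging} $y_t\in\Z$. We call it an $a$-string and put $\alpha_t=\alpha_a$. Let $\cR$ be the set of finite multisets of strings of positive length. Let $\cR^+\subset\cR$ consist of those with all coriggings nonnegative. For $T\in\cR$ put
\[
\beta_k(T)=\sum_{t\in T,\ i_t\ge k}\alpha_t,\qquad \cc(T)=\frac12\sum_{k\ge1}|\beta_k(T)|^2,\qquad y(T)=\sum_{t\in T}y_t .
\]
Given $L$, let $\mu_k=\sum_r\sum_{s\ge k}L^{(r)}_s\varpi_r$. The weight, vacancy numbers and \textbf{riggings} of $R\in\cR$ are
\[
\wt R=\sum_k(\mu_k-\beta_k(R)),\qquad p^{(a)}_i=\sum_{k\le i}(\mu_k-\beta_k(R)|\alpha_a),\qquad x_t=p^{(a)}_{i_t}-y_t .
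\]
We write $x(T)$ for the sum of these riggings over $T\subset R$. The highest weight rigged configurations are the $R\in\cR^+$ with all $x_t\ge0$.

We recall the classical operators of~\cite{S06}. The operator $e_a$ takes the shortest $a$-string among those of smallest rigging, provided that this rigging is negative. It removes a box from that string and raises its rigging by one. All other coriggings stay fixed. The operator $f_a$ is the inverse of $e_a$; a string that it creates has rigging $-1$, and it is undefined if the result leaves $\cR^+$. The set $\RC(L)\subset\cR^+$ generated by the highest weight rigged configurations is a classical crystal with one component $B(\wt R)$ for each of them~\cite[Theorem 3.7]{S06}. The fermionic formula at $q=1$~\cite{Nak03,DK} says that
\begin{equation}\label{eq.count}
\RC(L)\text{ and }B_L\text{ have the same classical character.}
\end{equation}

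Let $X_L:\cR\to\cR$ add $\sum_sL^{(a)}_s\min(i,s)$ to the corigging of each $a$-string of length $i$. We write $X_{a,s}$ if $L$ has a single factor $B^{a,s}$, and $X_a=X_{a,1}$. The riggings of $R$ for $L'$ equal those of $X_LR$ for $L+L'$.

\begin{definition}\label{def.rho}
Let $y_0$ be the smallest corigging of an $a$-string of $R$, and let $t_0=(a,\ell,y_0)$ be a shortest such string. Then $\rho_aR$ is obtained by replacing $t_0$ with $(a,\ell-1,y_0+1)$, and adding $(\alpha_a|\alpha_t)$ to the corigging of every other string $t$ with $i_t\ge\ell$.

On $\cR$ we apply $\rho_a$ only if $y_0<0$, and we discard the new string if $\ell=1$. We call this a \textbf{raising step} of type $(a,y_0)$. Its \textbf{defect} is $-y_0-1$ if $\ell=1$, and $0$ otherwise.
\end{definition}

Every $R\in\cR$ reaches $\cR^+$ after finitely many raising steps. Put
\[
m_L(R)=\min_{T\subset R}\bigl(\cc(T)+x(T)\bigr),\qquad \tau(R)=\min_{T\subset R}\bigl(\cc(T)+y(T)\bigr).
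\]
Both numbers are at most $0$.

\begin{lemma}\label{lem.inv}
A raising step preserves $m_L$ and increases $\tau$ by its defect.
\end{lemma}

\begin{proof}
For $S\subset R$ let $G(S)=\sum_k(\mu_k|\beta_k(S))-\cc(S)-y(S)$. Expanding gives $\cc(R\setminus S)+x(R\setminus S)=G(R)-G(S)$. Hence
\begin{equation}\label{eq.mG}
m_L(R)=G(R)-\max G,\qquad\text{and}\quad \tau(R)=-\max G\ \text{ if }L=0 .
\end{equation}
Keep the shortened string for the moment even if it is empty. Let $G'$ be the function $G$ of $\rho_aR$, increased by $(\mu_\ell|\alpha_a)$. Put $d_k=(\mu_k-\beta_k(S)|\alpha_a)$. Then $G'(S)=G(S)$ if $t_0\in S$, and $G'(S)=G(S)+d_\ell$ otherwise. Also $d_{k+1}\le d_k$ unless $S$ has an $a$-string of length $k$.

Let $t_0\notin S$. If $d_\ell<0$, then $S$ has an $a$-string of length at least $\ell$. Exchanging the shortest one $t$ for $t_0$ changes $G$ by $y_t-y_0+\sum_{\ell<k\le i_t}(-d_k-1)\ge0$. If $d_\ell>0$, let $t$ be the longest $a$-string of $S$ shorter than $\ell$, or $(a,0,0)$ if there is none. Exchanging $t$ for the shortened $t_0$ changes $G'$ by $y_t-y_0-1+\sum_{i_t<k<\ell}(d_k-1)\ge0$. Therefore $\max G'=\max G$, and $G'(R)=G(R)$. Discarding an empty string lowers both $G'(R)$ and $\max G'$ by the defect.
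\end{proof}

The operator $e_a$ is the raising step with riggings in place of coriggings, and this exchange turns $\tau$ into $m_L$. A step that undoes $f_a$ has defect zero. Since $m_L=0$ on highest weight elements, we obtain
\begin{equation}\label{eq.incl}
m_L(R)=0\qquad\text{for all }R\in\RC(L).
\end{equation}

\section{Affine crystal structure on rigged configurations}\label{sec.affine}

\subsection{The affine operators}
An \textbf{extended configuration} is a multiset of strings whose lengths are arbitrary integers. It has finitely many distinct strings, possibly with infinite multiplicity, and at least $\theta_a$ strings of each color $a$. For $R\in\cR$ let $R^\circ$ be $R$ together with the \textbf{sea}, which consists of infinitely many strings $(a,0,0)$ of every color.

A \textbf{selection} is a submultiset $S$ with $\sum_{t\in S}\alpha_t=\theta$. Its \textbf{score} is
\begin{equation}\label{eq.score}
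\Gamma(S)=\frac12\sum_{t,v\in S}(\alpha_t|\alpha_v)\max(i_t,i_v)-y(S).
\end{equation}
Let $\varphi$ denote the largest score, and call the selections that attain it \textbf{optimal}. Put $\eta_k(S)=\sum_{t\in S,\,i_t\le k}\alpha_t$. If all lengths in $S$ are at least $k_0$, then
\begin{equation}\label{eq.score2}
\Gamma(S)=k_0+\sum_{k\ge k_0}\bigl(1-\tfrac12|\eta_k(S)|^2\bigr)-y(S).
\end{equation}
In particular $\Gamma(S)\le\min_{t\in S}i_t-y(S)$. We say that $S$ is \textbf{shorter} than $T$ if $\eta_k(S)\ge\eta_k(T)$ coefficientwise for all $k$, and we write this as $\eta(S)\ge\eta(T)$.

\begin{lemma}
There is a unique shortest and a unique longest optimal selection.
\end{lemma}

\begin{proof}
Order the strings of each color totally, refining the order by length. Given selections $S$ and $T$, compare their $j$-th strings of each color. Put the earlier one into $S\wedge T$ and the later one into $S\vee T$. This preserves the total corigging, and replaces $\eta_k(S),\eta_k(T)$ by their coefficientwise maximum and minimum. Since $(\alpha_a|\alpha_b)\le0$ for $a\ne b$, the sum of their square lengths does not increase. By~\eqref{eq.score2}, optimal selections are closed under $\wedge$ and $\vee$. Finally, an optimal selection is determined as a multiset by $\eta$, because it uses the smallest coriggings available for each color and length.
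\end{proof}

\begin{definition}\label{def.EF}
Define two operators on extended configurations.
\begin{enumerate}
\item $F$ shortens by one each string of the shortest optimal selection $S$, keeping its corigging. It adds $(\eta_{i_t}(S)|\alpha_t)$ to the corigging of every other string $t$.
\item $E$ lengthens by one each string of the longest optimal selection $S$, keeping its corigging. It subtracts $(\eta_{i_t-1}(S)|\alpha_t)$ from the corigging of every other string $t$.
\end{enumerate}
For $R\in\cR^+$ we put $\varphi(R)=\varphi(R^\circ)\ge0$. We define $ER$, and $FR$ if $\varphi(R)>0$, by acting on $R^\circ$ and discarding the empty strings.
\end{definition}

In other words, the selected strings keep their coriggings and all other strings keep their riggings. If $R\in\cR^+$ and $\varphi(R)>0$, then by~\eqref{eq.score2} all selected strings have length at least $\varphi(R)$, and those of length one have corigging $0$. So $F(R^\circ)=(FR)^\circ$.

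\begin{theorem}\label{thm.main}
Let $\geh$ be of type $A_n^{(1)}$, $D_n^{(1)}$ or $E_n^{(1)}$, and let $L$ be arbitrary. For $R\in\RC(L)$ put $\varphi_0(R)=\varphi(R)$ and $\varepsilon_0(R)=\varphi(R)+(\theta|\wt R)$. Define
\[
f_0R=FR\ \text{ if }\varphi_0(R)>0,\qquad e_0R=ER\ \text{ if }\varepsilon_0(R)>0,
\]
and let the operators be zero otherwise. Then $\RC(L)$ is an affine crystal, and there is an affine crystal isomorphism $\Psi:\RC(L)\to B_L$.
\end{theorem}

In types $A$ and $D$ the map $\Psi$ is the usual bijection (Remark~\ref{rem.unique}).

\begin{example}
Take $(B^{1,1})^{\ot3}$ of type $D_4^{(1)}$. The element $\bar1\ot2\ot1$ corresponds to the strings
\[
(1,2,0),\ (1,1,0),\ (2,1,0),\ (2,1,0),\ (3,1,0),\ (4,1,0).
\]
The five strings of length one form the only optimal selection, with score $1$. So $f_0$ leaves only $(1,2,0)$, which corresponds to $2\ot2\ot1$. The operator $e_0$ produces six strings of length two and corigging zero, which correspond to $\bar1\ot\bar1\ot1$.
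\end{example}

\subsection{Commutation with $\rho_a$}
On extended configurations we apply $\rho_a$ for any $y_0$ and discard nothing. It is then a bijection. Its inverse lengthens the longest $a$-string of smallest corigging.

\begin{proposition}\label{prop.comm}
Let $R$ be an extended configuration and $a\in I_0$.
\begin{enumerate}
\item $\varphi(\rho_aR)=\varphi(R)-(\theta|\alpha_a)$.
\item The smallest corigging of color $a$ is the same in $R$ and in $FR$.
\item $F$ and $E$ commute with $\rho_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\kappa\in\{0,\theta\}$. Subtract $\sum_{t\in S}(\kappa|\alpha_t)i_t$ from the score, and replace $\eta_{i_t}$ by $\eta_{i_t}-\kappa$ in the definition of $F$. We prove the statements about $\varphi$ and $F$ in this generality, with $m=(\theta-\kappa|\alpha_a)$ in place of $(\theta|\alpha_a)$.

This also covers $E$. Indeed, negating all lengths turns $E$ into the operator $F$ for $\kappa=\theta$. It turns $\rho_a^{-1}$ into $\rho_a$ followed by the shift $y_t\mapsto y_t-(\alpha_a|\alpha_t)$ of all coriggings. That shift changes all scores equally, so it commutes with $F$.

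Put $g_k(S)=(\eta_k(S)-\kappa|\alpha_a)$. It is $\le0$ for $k\ll0$ and $\ge0$ for $k\gg0$. Moreover $g_k\le g_{k-1}$ unless $S$ has an $a$-string of length $k$. By~\eqref{eq.score2}, exchanging an $a$-string $v\in S$ for an $a$-string $t\notin S$ changes the score by
\begin{equation}\label{eq.swap}
y_v-y_t+\sum_{i_v\le k<i_t}(g_k-1)+\sum_{i_t\le k<i_v}(-g_k-1).
\end{equation}

Let $t_0=(a,\ell,y_0)$ be as in Definition~\ref{def.rho}, and identify the strings of $R$ and $R'=\rho_aR$. We compute $\eta$ and $g$ with the lengths in $R$, and $\eta'$ with those in $R'$. Thus $\eta'(T)=\eta(T)$, except that $\eta'_{\ell-1}(T)=\eta_{\ell-1}(T)+\alpha_a$ if $t_0\in T$. Let $S$ and $S'$ be the shortest optimal selections of $R$ and $R'$. We choose each to contain $t_0$ if it contains a string identical to $t_0$ in the respective configuration.

\textbf{Step 1.} Suppose that $t\notin S$ is an $a$-string with $g=g_{i_t}(S)<0$. Then $S$ has a longer $a$-string; let $v$ be the shortest one. Exchanging $v$ for $t$ must lower the score, so~\eqref{eq.swap} gives $y_t+g\ge y_v\ge y_0$. Hence
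\begin{equation}\label{eq.min}
\text{all $a$-strings of $FR$ have corigging at least $y_0$.}
\end{equation}
All $a$-strings of $R'$ have corigging at least $y_0+1$, so the same holds for $FR'$.

\textbf{Step 2.} A direct computation gives the scores in $R'$:
\begin{equation}\label{eq.change}
\Gamma'(T)=\Gamma(T)-m+\begin{cases}0&\text{if }t_0\in T,\\ g_{\ell-1}(T)&\text{if }t_0\notin T.\end{cases}
\end{equation}
Suppose that $t_0\notin S$ and $g_{\ell-1}(S)<0$. Then $S$ has an $a$-string of length at least $\ell$, and exchanging the shortest one for $t_0$ does not lower the score. This contradicts the choice of $S$. So $\varphi(R')\ge\varphi(R)-m$.

Suppose that $t_0\notin S'$ and $g_{\ell-1}(S')>0$. Then $S'$ has an $a$-string shorter than $\ell$; let $v$ be the longest one. Since $y_v\ge y_0+1$, the selection $T=S'-v+t_0$ is again optimal in $R'$. In all cases $\varphi(R')\le\varphi(R)-m$ follows.

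This proves (1). It also shows that $S$ is optimal in $R'$, and that $t_0\in S$ or $g_{\ell-1}(S)=0$. In particular $\eta'(S')\ge\eta'(S)$.

\textbf{Step 3.} We show that $FR'$ arises from $FR$ by the move of Definition~\ref{def.rho}, performed at some $a$-string $t_1$ of corigging $y_0$. This suffices. Indeed, the move does not change shorter strings, so by Step 1 these have corigging greater than $y_0$. Together with~\eqref{eq.min}, this says that the move is $\rho_a$, and it gives (2). In each case below the two routes remove the same boxes, so we only need to compare the strings that get shortened.

\emph{Case 1: $t_0\in S'$ or $g_{\ell-1}(S')\le0$.} By~\eqref{eq.change}, $S'$ is optimal in $R$, so $\eta(S)\ge\eta(S')$. If $\eta'(S)\neq\eta'(S')$, these inequalities force $\eta(S)=\eta(S')$ and $t_0\in S'\setminus S$, against the choice of $S$. So we may take $S'=S$. We put $t_1=t_0$.

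If $t_0\in S$, both routes turn $t_0$ into $(a,\ell-2,y_0+1)$. Both add $(\alpha_a|\alpha_t)$ to the corigging of another $t\in S$ exactly when $i_t\ge\ell$.

If $t_0\notin S$, then $S$ has no $a$-string of length $\ell$, by optimality and the choice of $S$. So $g_\ell(S)\le g_{\ell-1}(S)=0$, and~\eqref{eq.min} forces $g_\ell(S)=0$. Hence $S$ has no string of length $\ell$ of an adjacent color either. The two routes therefore agree on $S$, and both turn $t_0$ into $(a,\ell-1,y_0+1)$.

\emph{Case 2: $t_0\notin S'$ and $g_{\ell-1}(S')>0$.} Let $v$ and $T$ be as in Step 2, and put $j=i_v$. The exchange does not change the score, so $y_v=y_0+1$. By the choice of $S'$ we have $j<\ell-1$. Then~\eqref{eq.swap} gives $g_k(S')=1$ for $j\le k\le\ell-1$. So $S'$ has no string of color $a$, or of an adjacent color, with length in $(j,\ell-1]$.

Since $T$ is optimal in $R$, we have $\eta(T)\le\eta(S)\le\eta'(S)\le\eta(S')$. The outer terms differ by $\alpha_a$ for $j\le k\le\ell-1$ and agree otherwise. If $\eta_{\ell-1}(S)=\eta_{\ell-1}(S')$, then $t_0\notin S$ and $g_{\ell-1}(S)=1$, contrary to Step 2. So $\eta_{\ell-1}(S)=\eta_{\ell-1}(T)$. The coefficient of $\alpha_a$ in $\eta_k(T)$ is constant for $j\le k\le\ell-1$, so $\eta(S)=\eta(T)$. We may therefore take $S=T$.

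We put $t_1=v$; its corigging in $FR$ is $y_v+g_j(T)=y_0$. Both routes turn $v$ into $(a,j-1,y_0+1)$ and $t_0$ into $(a,\ell-1,y_0+2)$. They agree on $S\cap S'$, because no relevant length lies in $(j,\ell-1]$.
\end{proof}

By (2), $FR\in\cR^+$ whenever $R\in\cR^+$ and $\varphi(R)>0$. For an extended configuration $R$, let $S^-$ be the image in $FR$ of the shortest optimal selection. Its score is $\varphi(R)-1$. Comparing scores and lengths shows that
\begin{equation}\label{eq.EF}
EFR=R\iff S^-\text{ is the longest optimal selection of }FR .
\end{equation}

\section{Combinatorial bijection}\label{sec.bij}

\subsection{Paths}
Let $\cP$ be the direct limit of the sets $B_L$ under the maps $b\mapsto b\ot u_{L'}$, and let $\mathbf u\in\cP$ be the class of $u_L$. The \textbf{deficit} $\wt u_L-\wt b$, the function $\varphi_0$ and the operator $f_0$ are well defined on $\cP$. Every $p\in\cP$ can be written uniquely as $c\ot\delta_Lp$ with $c\in B_L$ and $\delta_Lp\in\cP$. We have $\delta_L\delta_{L'}=\delta_{L+L'}$, and $p\in B_L$ if and only if $\delta_Lp=\mathbf u$.

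Let $J\subset I_0$ have at most two elements. By~\eqref{eq.count}, the elements of $B^{r,s}$ with deficit supported on $J$ form the $J$-crystal $B(s\varpi_r)$ if $r\in J$, and reduce to $u_{r,s}$ otherwise. A tensor product of two such $J$-crystals is multiplicity free. So on these elements our identifications are the combinatorial $R$-matrices of type $J$. In particular, let $c\in B^{a,s}$ and $c'\in B^{b,s'}$ have deficits in $\Z\alpha_a$ and $\Z\alpha_b$, with $a\neq b$. Then $c\ot c'=c'\ot c$ if one of them has deficit zero, or if $a$ and $b$ are not adjacent.

We need the known bijection only in types $A_1$ and $A_2$. There, by~\cite{KSS,DS}, we have classical crystal isomorphisms $\Phi:\RC(L)\to B_L$ compatible with the $R$-matrices. The algorithm for $\Phi$ removes tensor factors from the left and only inspects lengths and coriggings. Hence it defines a bijection $\Phi:\cR^+\to\cP$, and it has the following properties.
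\begin{enumerate}
\item[(A1)] $\Phi(X_{a,s}R)=u_{a,s}\ot\Phi(R)$.
\item[(A2)] Suppose that $R$ has an $a$-string of corigging $0$, the shortest having length $\ell$. Suppose also that all strings of the other color of length at least $\ell$ have positive corigging. Then $\Phi(R)=f_au_a\ot\Phi(\rho_aX_a^{-1}R)$.
\end{enumerate}
We write $\Phi_a$ for the bijection of type $A_1$ at the node $a$. Its values are represented in products of crystals $B^{a,s}$.

\subsection{Construction of $\Psi$}
Fix an ordering $a_1,\dots,a_n$ of $I_0$. The \textbf{reduced corigging} of $t\in R$ is $y_t-\sum_v\min(i_t,i_v)$, where $v$ runs over the strings whose color is adjacent to and precedes that of $t$. Let $\overline R^{\,a}$ consist of the $a$-strings with their reduced coriggings. Call $R$ \textbf{separated} if all reduced coriggings are nonnegative, and in that case put
\begin{equation}\label{eq.blocks}
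\Psi(R)=\Phi_{a_1}(\overline R^{\,a_1})\ot\cdots\ot\Phi_{a_n}(\overline R^{\,a_n})\in\cP .
\end{equation}
The element $u_{a,s}$ commutes with the blocks of the other colors. So~\eqref{eq.blocks} does not depend on the representatives of the blocks, and by (A1) we have $\Psi(X_LR)=u_L\ot\Psi(R)$ for separated $R$.

If $R$ is separated for all orderings, then~\eqref{eq.blocks} does not depend on the ordering. To see this, interchange two consecutive colors $a,b$. If they are not adjacent, the two blocks commute. If they are adjacent, consider the $a$- and $b$-strings, with coriggings reduced by the colors preceding both, as a configuration of type $A_2$. Remove factors $B^{a,1}$ by (A1) and (A2). The reduced coriggings of color $b$ do not change in this process, so the hypothesis of (A2) on color $b$ always holds. Thus $\Phi$ gives the product of the two blocks in the order $a,b$. In the same way it gives the product in the order $b,a$.

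For arbitrary $R\in\cR$ we now put $\Psi(R)=\delta_L\Psi(X_LR)$, with $L$ large. This does not depend on $L$, agrees with~\eqref{eq.blocks} for any ordering that separates $R$, and satisfies
\begin{equation}\label{eq.delta}
\Psi(X_L^{-1}R)=\delta_L\Psi(R)\qquad\text{for all $R\in\cR$ and all $L$.}
\end{equation}

\begin{lemma}\label{lem.vac}
If $R\in\cR^+$, then $\Psi(X_LR)=u_L\ot\Psi(R)$ for all $L$.
\end{lemma}

\begin{proof}
Let $K$ be the number of boxes of $R$. Call a color small if it has a corigging less than $K$. We use induction on the number of small colors. If there is at most one, put it first; then $R$ is separated.

Otherwise let $a\ne b$ be small, and write $U_a=u_a^{\ot K}$, $U_b=u_b^{\ot K}$. By~\eqref{eq.delta}, $\Psi(X_a^KR)=c\ot\Psi(R)$ and $\Psi(X_b^KR)=c'\ot\Psi(R)$ for some $c\in(B^{a,1})^{\ot K}$ and $c'\in(B^{b,1})^{\ot K}$. Computing $\Psi(X_a^KX_b^KR)$ in two ways by induction gives $U_b\ot c=U_a\ot c'$.

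Classical operators $e_j$ act on the right factor of both sides. So one sequence of them raises both $c$ and $c'$ to highest weight elements, with a common deficit $\beta$. Both $K\varpi_a-\beta$ and $K\varpi_b-\beta$ are dominant. Hence $(\beta|\alpha_j)\le0$ for all $j$, and so $\beta=0$. The last operator of the sequence would have to be both $e_a$ and $e_b$, so the sequence is empty. Thus $\Psi(X_a^KR)=U_a\ot\Psi(R)$.

The same equation holds for $X_LR$, by this argument or by induction. Therefore $U_a\ot\Psi(X_LR)=\Psi(X_LX_a^KR)=u_L\ot U_a\ot\Psi(R)$, and we cancel $U_a$.
\end{proof}

\begin{lemma}\label{lem.record}
Suppose that a sequence of raising steps leads from $R\in\cR$ to $R'\in\cR^+$. Then $\Psi(R)=\Psi(R')$. If all factors of $L$ are single columns $B^{b,1}$, then the element $c\in B_L$ with $\Psi(X_LR)=c\ot\Psi(R)$ depends only on the sequence of types of the steps.
\end{lemma}

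\begin{proof}
By~\eqref{eq.delta} we may assume that $L$ has $N\gg0$ factors $B^{b,1}$ for every $b$. Consider one step $R\mapsto\rho_aR$ of type $(a,y_0)$, and put the color $a$ first. The step does not change the reduced coriggings of the other colors. So $\Psi(X_LR)$ and $\Psi(X_L\rho_aR)$ differ only in the first block. Let $D$ consist of the $a$-strings of $X_a^{-y_0-1}\rho_aR$. By (A1) and (A2), the two first blocks are
\[
u_a^{\ot(N+y_0)}\ot f_au_a\ot\Phi_a(D)\qquad\text{and}\qquad u_a^{\ot(N+y_0)}\ot u_a\ot\Phi_a(D).
\]
They differ in one of the first $N$ factors. Hence $\Psi(R)=\Psi(\rho_aR)$, and the element $c$ for $R$ is determined by $(a,y_0)$ and the element $c$ for $\rho_aR$. For $R'$ it is $u_L$, by Lemma~\ref{lem.vac}.
\end{proof}

\begin{proposition}\label{prop.classical}
The map $\Psi:\cR^+\to\cP$ is a bijection. It restricts to classical crystal isomorphisms $\RC(L)\to B_L$, and $\RC(L)=\{R\in\cR^+\mid m_L(R)=0\}$.
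\end{proposition}

\begin{proof}
On separated configurations $\Psi$ is injective and $\Psi(R)$ has deficit $\sum_ti_t\alpha_t$. By Lemma~\ref{lem.vac} both facts extend to $\cR^+$.

Let $R\in\cR^+$, and raise $X_L^{-1}R$ to $R'\in\cR^+$. Then $\delta_L\Psi(R)=\Psi(R')$, so $\Psi(R)\in B_L$ if and only if $R'$ is empty. By Lemma~\ref{lem.inv} and~\eqref{eq.mG},
\[
m_L(R)=m_0(X_L^{-1}R)=m_0(R')=-\cc(R')-y(R').
\]
Hence $\Psi(R)\in B_L$ if and only if $m_L(R)=0$. Now~\eqref{eq.incl} and~\eqref{eq.count} give the bijectivity and the description of $\RC(L)$.

It remains to show that $\Psi$ commutes with $e_a$. Adding $u_{L'}$ on the left preserves the riggings and commutes with $e_a$. So we may assume that all coriggings are large. Put the color $a$ last, and let $L_a$ be the part of $L$ of color $a$. The riggings of $\overline R^{\,a}$ in type $A_1$ for $L_a$ are the riggings of the $a$-strings of $R$. Since $m_L(R)=0$, we get $\overline R^{\,a}\in\RC(L_a)$. Thus~\eqref{eq.blocks} is an equality
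\[
\Psi(R)\ot u_{L''}=d\ot\Phi_a(\overline R^{\,a})
\]
in a finite tensor product, where $L''$ has no factor of color $a$ and the deficit of $d$ does not involve $\alpha_a$. Hence $e_a$ acts on $\Psi(R)$ on the left hand side, and on the last block on the right hand side. On rigged configurations $e_a$ changes only $\overline R^{\,a}$, by the operator of type $A_1$. Since $\Phi_a$ is a crystal isomorphism, the claim follows.
\end{proof}

\begin{remark}\label{rem.unique}
The map $\Psi:\cR^+\to\cP$ is the only one that restricts to classical isomorphisms $\RC(L)\to B_L$ and satisfies Lemma~\ref{lem.vac}. Indeed, let $R\ne\emptyset$ have large coriggings. Choose $L$ so that the smallest rigging of some color $a$ is $-1$ and the riggings of all other colors are large. Then $m_L(R)=0$ and $\Psi(R)=f_a\Psi(e_aR)$, which determines $\Psi$ by induction on the number of boxes.

The bijections of~\cite{KSS,DS,OSSS} in types $A$ and $D$ are $R$-invariant classical isomorphisms. By their recursive definition they are compatible with adding $u_L$ on either side. So they coincide with $\Psi$. For a single factor of type $D_n^{(1)}$ we recover the affine structure of~\cite{OSS13}.
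\end{remark}

\subsection{Proof of Theorem~\ref{thm.main}}
By Proposition~\ref{prop.classical} it suffices to prove the following for $R\in\cR^+$.
\begin{enumerate}
\item[(a)] $\varphi_0(\Psi(R))=\varphi(R)$.
\item[(b)] If $\varphi(R)>0$, then $\Psi(FR)=f_0\Psi(R)$.
\item[(c)] If $\varphi(R)>0$, then $EFR=R$.
\end{enumerate}

Let $C$ be the tensor product with $(\theta|\alpha_a)$ factors $B^{a,1}$, and let $X_\theta$ be the corresponding shift $y_t\mapsto y_t+(\theta|\alpha_t)$. This is the adjoint crystal of~\cite{BFKL}. Classically it is $B(\theta)\oplus B(0)$, and we write $B(0)=\{o\}$. Its only $0$-string with three elements runs from weight $-\theta$ through $o$ to weight $\theta$. So $\varepsilon_0(o)=\varphi_0(o)=1$, while for $c\ne o$
\[
\varphi_0(c)=\max(0,-(\theta|\wt c)),\qquad\varepsilon_0(c)=\max(0,(\theta|\wt c)).
\]

Raise $\tilde R=X_\theta^{-1}R$ to $R'\in\cR^+$. Then $\Psi(R)=c\ot\Psi(R')$ with $c\in C$. We use induction on the number of boxes, and then on $y(R)$; statement (a) is proved for all $R$ first. The configuration $R'$ is smaller than $R$ unless $R$ has no string with $(\theta|\alpha_t)>0$. In that case $\varphi(R)=0$, since every selection meets the sea. Also $\Psi(R)=u\ot\Psi(R)$ with $\wt u=\theta$, so $\varphi_0(\Psi(R))=0$ by~\eqref{eq.tensor}.

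Let $Z$ consist of $\theta_a$ strings $(a,1,0)$ for each $a$.

\medskip\noindent\textbf{Case 1: $R$ contains $Z$.} We can raise $\tilde R$ by deleting the strings of $Z$ one at a time. Indeed, if the remaining strings of $Z$ have roots summing to $\beta\neq0$, then every corigging has been lowered by $(\beta|\alpha_t)$. We then choose $a$ with $(\beta|\alpha_a)>0$ and apply $\rho_a$. Thus $R=R'\sqcup Z$, and the types of the steps do not depend on $R'$. As $Z$ is the highest weight rigged configuration of weight $0$ for $C$, Lemma~\ref{lem.record} gives
\begin{equation}\label{eq.Z}
\Psi(R'\sqcup Z)=o\ot\Psi(R')\qquad\text{for all }R'\in\cR^+.
\end{equation}
A selection meeting $Z$ has score at most $1$, and $\Gamma(Z)=1$. So $\varphi(R)=\max(1,\varphi(R'))$, and (a) follows from~\eqref{eq.tensor}.

If $\varphi(R')\ge2$, then $FR=FR'\sqcup Z$, and (b) follows by induction. The selection $S^-$ is optimal in $FR$, and its strings of length one have corigging $0$. A longer selection has no more strings of length one of any color, so it does not need $Z$. Hence (c) follows by induction from~\eqref{eq.EF}.

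If $\varphi(R')\le1$, the shortest optimal selection is $Z$. So $FR=X_\theta R'$, which corresponds to $f_0o\ot\Psi(R')$. This is (b). For (c), let $T$ be a selection of $(X_\theta R')^\circ$ with $\beta=\theta-\eta_0(T)\ne0$. Its score is its score in $R'$ minus $(\theta|\beta)$. This is at most $-1$ if $\beta=\theta$, and at most $-\frac12|\beta|^2$ otherwise, by~\eqref{eq.score2}. So the only optimal selection lies in the sea, as required.

\medskip\noindent\textbf{Case 2: $R$ does not contain $Z$.} Then $c\ne o$, by~\eqref{eq.Z} and injectivity. For $T\subset R$,
\[
\cc(T)+y(T)-(\theta|\beta_1(T))=\tfrac12|\beta_1(T)-\theta|^2-1+\tfrac12\sum_{k\ge2}|\beta_k(T)|^2+y(T),
\]
which is negative only for $T=Z$. So $\tau(\tilde R)=0$, and by Lemma~\ref{lem.inv} all raising steps have defect zero. Every discarded string therefore joins the sea, and we have extended configurations
\[
R_0=\tilde R^\circ,\qquad R_j=\rho_{a_j}R_{j-1},\qquad R_m=(R')^\circ .
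\]

\emph{Proof of} (a). Passing from $R^\circ$ to $R_0$ adds $2-(\theta|\eta_0(S))\le2$ to the score of $S$, with equality if $S$ avoids the sea. Hence $\varphi(R)=\max(0,\varphi(R_0)-2)$, and if $\varphi(R)>0$ the optimal selections are the same. Since $\sum_j\alpha_{a_j}=\theta-\wt c$, Proposition~\ref{prop.comm}(1) gives
\begin{equation}\label{eq.rec}
\varphi(R)=\max\bigl(0,\ \varphi(R')-(\theta|\wt c)\bigr).
\end{equation}
By~\eqref{eq.tensor}, $\varphi_0$ satisfies the same recursion.

\emph{Proof of} (b). Put $Q_j=FR_j$, so that $Q_j=\rho_{a_j}Q_{j-1}$ by Proposition~\ref{prop.comm}. In each color, $Q_j$ has one string of infinite multiplicity, of length $0$; we still call these strings the sea. Define $[Q_j]\in\cR$ by discarding the strings of length at most $0$, and subtracting from each corigging that of the sea of the same color.

If $\rho_{a_j}$ acts on a string of length at most $0$, it shifts the sea and the longer strings equally, so $[Q_j]=[Q_{j-1}]$. Otherwise it acts on a string whose corigging is smaller than that of the sea. Then the sea is unchanged and $[Q_{j-1}]\mapsto[Q_j]$ is a raising step. We have $[Q_0]=X_\theta^{-1}FR$. Hence $\Psi(FR)=\hat c\ot\Psi([Q_m])$ for some $\hat c\in C$.

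Suppose that $\varphi(R')>0$. Then $[Q_m]=FR'$. Counting boxes shows that all $m$ steps are raising steps, so the sea keeps corigging $0$. By Proposition~\ref{prop.comm}(2) the steps have the same types as those for $\tilde R$. So $\hat c=c$ by Lemma~\ref{lem.record}. By~\eqref{eq.rec} we have $\varphi(R')>\varepsilon_0(c)$. Thus $f_0$ acts on the factor $\Psi(R')$, and (b) follows by induction.

Suppose that $\varphi(R')=0$. The shortest optimal selection of $R_m$ lies in the sea, so $[Q_m]=R'$. Here $f_0$ acts on $c$, and $\wt\hat c=\wt c+\theta$. If this weight is nonzero, it determines $\hat c=f_0c$. If it is zero, then $\varphi(R)=2$, so $\varphi(FR)\ge1$. By (a) and~\eqref{eq.tensor} we get $\varphi_0(\hat c)\ge1$, so $\hat c=o=f_0c$.

\emph{Proof of} (c). We first claim that $EFR_m=R_m$. If $\varphi(R')>0$ this holds by induction. If $\varphi(R')=0$, then $S^-\subset Q_m$ consists of strings of length $-1$. Let $T$ be a selection of $Q_m$, and let $\beta$ be the sum of the roots of $T\setminus S^-$. By~\eqref{eq.score2} its score is its score in $R_m$ minus $1+\frac12|\beta|^2$. So $S^-$ is the only optimal selection, and the claim follows.

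Since $E$ and $F$ commute with the bijections $\rho_a$, we obtain $EFR_0=R_0$. Now let $S^-$ be the image of the shortest optimal selection of $R$, and let $T$ be the longest optimal selection of $(FR)^\circ$. By (a) and (b), $\varphi(FR)=\varphi(R)-1$, so $S^-$ is optimal and shorter than $T$. Hence the empty strings of $T$ can be taken from $S^-$. In $Q_0$ the scores of $T$ and $S^-$ are then both larger by $2$. As $S^-$ is the longest optimal selection of $Q_0$, we get $T=S^-$. This proves (c). \qed

\section{Nonsimply-laced types}\label{sec.fold}

Rigged configurations of the remaining types are realized by folding~\cite{OSS03,SS15}. For $\geh\ne A_{2n}^{(2)}$ the ambient types $\hat\geh$ are given by
\[
C_n^{(1)},D_{n+1}^{(2)}\subset A_{2n-1}^{(1)},\quad B_n^{(1)},A_{2n-1}^{(2)}\subset D_{n+1}^{(1)},\quad F_4^{(1)},E_6^{(2)}\subset E_6^{(1)},\quad G_2^{(1)},D_4^{(3)}\subset D_4^{(1)}.
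\]
A node $a$ of $\geh$ is an orbit $\hat a$ of mutually nonadjacent nodes under a diagram automorphism that fixes $0$. The scaling factor $\gamma_a$ is the order of the automorphism if $\geh$ is untwisted and $\hat a$ is a single node, and $1$ otherwise.

Let $\cR^v$ consist of the elements of $\cR^+$ for $\hat\geh$ that are invariant under the automorphism, and whose lengths and coriggings of colors in $\hat a$ are divisible by $\gamma_a$. Let $\hat L$ arise from $L$ by replacing $B^{a,s}$ with $\bigotimes_{b\in\hat a}\hat B^{b,\gamma_as}$. By~\cite{OSS03,SS15}, $\RC(L)$ is the subset of $\cR^v\cap\RC(\hat L)$ generated from its highest weight elements by the operators $f_a=\prod_{b\in\hat a}\hat f_b^{\gamma_a}$. Up to scaling by $\gamma_a$, these act on the strings of a color in $\hat a$ as in type $A_1$, and they fix the other coriggings. Statement~\eqref{eq.count} holds by~\cite{Her06,DK} in untwisted types and by~\cite{Her10,Lin} in twisted types. For $A_{2n}^{(2)}$ we use the embedding into type $A_{2n-1}^{(1)}$ and the scaling factors of~\cite{OSS18}.

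\begin{theorem}\label{thm.fold}
For every nonsimply-laced affine type and every $L$ there is an affine crystal isomorphism $\Psi:\RC(L)\to B_L$. Here $\varphi_0=\varphi/\gamma_0$, and $f_0=F^{\gamma_0}$, $e_0=E^{\gamma_0}$ whenever $\varphi_0>0$, respectively $\varepsilon_0>0$. The maps $\varphi$, $F$, $E$ are those of the ambient type.
\end{theorem}

\begin{proof}
For $A_{2n}^{(2)}$, the classical isomorphism of~\cite{OSS18} is the restriction of the type $A$ bijection to a virtual affine crystal. So the claim follows from Theorem~\ref{thm.main} and Remark~\ref{rem.unique}.

In the other types define $\cP$ as before, and let $\cP^c\subset\cP$ be the part represented in products of single columns. Such products are crystals of projected level zero LS paths~\cite{NS05}. Folding of paths~\cite{PS} embeds $B^{a,1}$ into $\bigotimes_{b\in\hat a}(\hat B^{b,1})^{\ot\gamma_a}$. This embedding $j$ turns $f_i$ into $\prod_{b\in\hat\imath}\hat f_b^{\gamma_i}$, multiplies $\varepsilon_i$ and $\varphi_i$ by $\gamma_i$, and respects tensor products. By connectedness it respects $R$-matrices. So it gives an injection $j:\cP^c\to\hat\cP$. The product of columns in which $B^{a,1}$ is embedded induces the same shift on $\cR^v$ as $\bigotimes_{b\in\hat a}\hat B^{b,\gamma_a}$. We write $X_L$ for $X_{\hat L}$.

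Order the ambient colors orbit by orbit. For separated $R\in\cR^v$, the reduced coriggings of colors in $\hat a$ are divisible by $\gamma_a$. Define $\Psi(R)$ by~\eqref{eq.blocks}, with one block for each orbit and with its lengths and reduced coriggings divided by $\gamma_a$. By (A1) and (A2), multiplying all lengths and coriggings by $\gamma$ repeats each letter of a block $\gamma$ times. Hence $j\Psi(R)=\hat\Psi(R)$. As before, $\Psi(X_LR)=u_L\ot\Psi(R)$ for separated $R$ and all $L$.

For any $R\in\cR^v$ put $\Psi(R)=\delta_{L'}\Psi(X_{L'}R)$, where $L'$ is a large array of columns. Then $j\Psi=\hat\Psi$ on $\cR^v$. So $\Psi$ is injective, and it satisfies Lemma~\ref{lem.vac} for arrays of columns. Applying a large such array and cancelling it, we obtain Lemma~\ref{lem.vac} for all $L$.

Let $R\in\RC(L)$, and choose $L'$ so large that $R''=X_L^{-1}X_{L'}R\in\cR^v$. Then $\delta_L\Psi(R)=\delta_{L'}\Psi(R'')$. The image of this element under $j$ is $\hat\Psi(X_{\hat L}^{-1}R)$, which equals $\mathbf u$ since $R\in\RC(\hat L)$. So $\Psi$ maps $\RC(L)$ into $B_L$, and onto it by~\eqref{eq.count}. It commutes with the classical operators by the last paragraph of the proof of Proposition~\ref{prop.classical}, with the orbit $\hat a$ placed last. Finally, $jf_0=\hat f_0^{\gamma_0}j$ and $\hat\varphi_0j=\gamma_0\varphi_0$. The formulas for $\varphi_0$, $f_0$ and $e_0$ therefore follow from (a)--(c) for $\hat\geh$.
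\end{proof}

\section{Level restriction and open questions}\label{sec.level}

A classically highest weight element $b\in B_L$ is \textbf{restricted of level $\ell$} if $\varepsilon_0(b)\le\ell$.

\begin{corollary}\label{cor.level}
Let $\geh$ be of type $A_n^{(1)}$, $D_n^{(1)}$ or $E_n^{(1)}$. The elements of weight $\lambda$ restricted of level $\ell$ correspond to the highest weight rigged configurations of weight $\lambda$ with $\varphi(R)\le\ell-(\theta|\lambda)$. If $\lambda=0$ and all factors $B^{r,s}$ have $s\le\ell$, this condition says that all strings have length at most $\ell$.
\end{corollary}

\begin{proof}
The first statement is part of Theorem~\ref{thm.main}. If all lengths are at most $\ell$, then $\varphi(R)\le\ell$ by~\eqref{eq.score2}. Conversely, let the largest length be $i>\ell$. Then $p_i^{(a)}=0$ and $p_{i-1}^{(a)}=(\beta_i(R)|\alpha_a)$ for all $a$. Vacancy numbers of highest weight rigged configurations are nonnegative. So $\beta_i(R)$ is a nonzero dominant element of the root lattice, whence $\beta_i(R)\ge\theta$. The strings of length $i$ have corigging $0$, so they contain a selection of score $i>\ell$.
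\end{proof}

In type $D_n^{(1)}$ the bijection sends the coenergy $\overline D$ to the cocharge, after riggings and coriggings are interchanged~\cite{OSSS}. This interchange preserves lengths. By Remark~\ref{rem.unique} and Corollary~\ref{cor.level}, if all factors have $s\le\ell$, we obtain the level-restricted fermionic formula conjectured in~\cite{HKOTY}:
\[
\sum_bq^{\overline D(b)}=\sum_\nu q^{\cc(\nu)}\prod_{a,i}\begin{bmatrix}m_i^{(a)}+p_i^{(a)}\\ m_i^{(a)}\end{bmatrix}_q .
\]
Here $b$ runs over the elements of weight $0$ restricted of level $\ell$. The configuration $\nu$ runs over the admissible configurations of weight $0$ with all lengths at most $\ell$, and $m_i^{(a)}$ is its number of $a$-strings of length $i$.

We have not compared energy and cocharge in exceptional types, so the graded $X=M$ conjecture is not proved here for those types. We also leave open whether the new crystals are perfect, and whether the signs in their pseudobases can be removed.

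\end{document}
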